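\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,body={15.6cm,23cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Entropic repulsion beyond the leading order\\ for Gaussian interface models in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\varphi$ be the centred Gaussian field on $\Z^d$, $d\geq 2k+1$, with inverse covariance $\sum_{j=k}^Kq_j(-\Delta)^j$. We expand the logarithm of the probability that $\varphi$ is nonnegative on $[-N,N]^d$ up to an error $o(N^{d-2k})$. The known leading term, of order $N^{d-2k}\log N$, is followed by terms of order $N^{d-2k}\log\log N$ and $N^{d-2k}$, and we identify both. They are derived from a variational formula with error $O(N^{d-2k-\delta})$, which holds for a wider class of fields and needs no positivity of correlations. We also determine the mean of the conditioned field at every site up to $O(N^{-\delta})$, and prove that the recentred field converges to the unconditioned one.

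\medskip\noindent
Keywords: Hard Wall, Membrane Model, Free Field, Equilibrium Measure.
\end{abstract}

\section{Introduction and results}

A Gaussian interface $\varphi=\{\varphi_x\}_{x\in\Z^d}$ which must be nonnegative on a large set rises far above zero, to make room for its downward fluctuations. This is entropic repulsion. For $V\subset\R^d$ put $V_N=NV\cap\Z^d$ and
\[\Omega_N^+=\{\varphi_x\geq0\text{ for all }x\in V_N\}.\]
We ask how small $P(\Omega_N^+)$ is, and what the field looks like given $\Omega_N^+$.

For the free field in $d\geq3$, Bolthausen, Deuschel and Zeitouni \cite{BDZ} found the leading order of $\log P(\Omega_N^+)$ and of the height. Deuschel and Giacomin \cite{DG} showed that the conditioned free field, once recentred, converges to the free field. For higher-order models such as the membrane model, the leading order of the probability is due to Sakagawa \cite{Sak} and Kurt \cite{Kurt}, under a positivity assumption on the covariances. Feldheim, Feldheim and Muirhead \cite{FFM} removed this assumption. They obtained the leading order of the probability and of macroscopic averages for general stationary fields with a spectral singularity, with $V$ a ball, and conjectured that the convergence of the recentred field extends to such fields.

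Two recent papers on the free field look at finer scales. In $d=2$, Fels, Louidor and Wu \cite{FLW} found the order of the second term. In $d\geq 3$, Li and Shi \cite{LS} lowered the wall to a critical level, where the cost drops to order $N^{d-2}/\log N$. They showed that its leading term is the minimum of an energy plus an expected number of sites below the wall. We show that a formula of this kind holds for the wall at zero with a polynomially small relative error. This gives the second and third terms of $\log P(\Omega_N^+)$, which to our knowledge are new even for the free field.

Let $\Delta f(x)=\frac1{2d}\sum_{|y-x|=1}(f(y)-f(x))$ and $q(r)=\sum_{j=k}^Kq_jr^j$, with $k\geq1$ and $q_k\neq0$. Assume
\begin{itemize}
\item[(a)] $s:=d-2k\geq1$,
\item[(b)] $q(r)>0$ for $0<r\leq2$.
\end{itemize}
Let $P$ be the centred Gaussian law with covariance $G=q(-\Delta)^{-1}$, and put $g=G(0,0)$ and $\varkappa=gq_k/(2d)^k$.

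Let $R(x)=\gamma|x|^{-s}$ be the kernel on $\R^d$ with Fourier transform $1/(\varkappa|\zeta|^{2k})$. Let $\cH$ be the completion of $C_c^\infty(\R^d)$ for $\|h\|^2=\varkappa(2\pi)^{-d}\int|\zeta|^{2k}|\hat h|^2d\zeta$. The energy of a signed measure is
\[\cE(\nu)=\iint R(x-y)\,\nu(dx)\nu(dy)=\|R*\nu\|^2 .\]
The equilibrium measure $\mu$ maximises $2\nu(V)-\cE(\nu)$ among positive measures on $V$. We write $u=R*\mu$ and $\cC=\mu(V)=\cE(\mu)$. For $V=[-1,1]^d$ we have $\cC=gq_kC_k(V)$, with $C_k(V)$ the $k$-th order capacity of \cite{Kurt}, and the main theorem of \cite{Kurt} reads
\[\log P(\Omega_N^+)=-(1+o(1))\,2k\,\cC\,N^{d-2k}\log N .\]

The next terms come from a thin layer around the faces of the cube of codimension $n=2k-1$. Given such a face, write $x=(y,z)$, where $y\in[-1,1]^{s+1}$ lists the coordinates along the face and $z\in O=[0,\infty)^n$ the inward normal coordinates. By Proposition \ref{cube}, $\mu$ is carried by these faces and has a density $\sigma$ on them, and
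\[\ell_y(z)=\lim_{\eps\downarrow0}\eps^{-1}\big(u(y,\eps z)-1\big)\geq 0\]
exists for $\mu$-almost every $y$. For a probability density $p$ on $O$ set
\begin{align*}
Q(p)&=\beta\iint\big(|z|+|z'|-|z-z'|\big)p(z)p(z')\,dz\,dz',\qquad \beta=\frac{\pi^k}{\varkappa(2\pi)^n(k-1)!},\\
I_y(p)&=\frac{\sigma(y)}2\,Q(p)+\int\ell_y\,p+\int p\log p .
\end{align*}
Let $I^*(y)$ be the infimum of $I_y(p)$ over bounded, compactly supported $p$.

\begin{theorem}\label{expansion}
Assume {\rm(a)} and {\rm(b)}, and let $V=[-1,1]^d$. Then
\[\log P(\Omega_N^+)=-N^{d-2k}\Big[\,2k\,\cC\log N-\big(2k-\tfrac12\big)\,\cC\log\log N+A+o(1)\Big],\]
where $A$ is the finite constant
\[A=\cC\Big(1-\tfrac12\log(2\pi)-\big(2k-\tfrac12\big)\log(4k)\Big)-\int(I^*+\log\sigma)\,d\mu .\]
For $k=1$ it equals $\cC\big(2-\log(8\sqrt{2\pi})\big)-\int\log\big(\sigma^2/(2\varkappa)\big)\,d\mu$.
\end{theorem}

The formula behind this expansion holds in greater generality. Let $k\in(0,d/2)$ be real and $s=d-2k$. We say that (H) holds if $V$ is a compact convex set with $0$ in its interior, and $P$ is a stationary centred Gaussian law on $\R^{\Z^d}$, with covariance $G$ and variance $g$, such that
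\begin{itemize}
\item[(H1)] $G(0,x)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}e^{ix\cdot\zeta}J(\zeta)^{-1}d\zeta$, where $J$ is even, periodic, H\"older continuous, and comparable to $|\zeta|^{2k}$ on $[-\pi,\pi]^d$;
\item[(H2)] $G(0,x)/g=\gamma|x|^{-s}+O(|x|^{-s-\tau})$ for some $\gamma>0$ and $0<\tau<\min(1,2k)$.
\end{itemize}
Here $\gamma$ determines $R$, and hence $\varkappa$, $\cH$, $\mu$ and $u$. By Lemma \ref{green}, this covers the models above and the fractional fields with $G=(-\Delta)^{-k}$. Let $\Phi$ be the standard normal distribution function, $U=-\log\Phi$, and
\begin{equation}\label{MN}
M_N=\min_{h\in\cH}\Big\{\frac12\|h\|^2+N^{2k}\int_VU(h(x))\,dx\Big\}.
\end{equation}
The minimiser is unique and continuous, and we call it $h_N$.

\begin{theorem}\label{formula}
Under {\rm(H)} there is $\delta>0$ such that
\[\log P(\Omega_N^+)=-N^{d-2k}\big(M_N+O(N^{-\delta})\big).\]
\end{theorem}

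The error is small enough to determine the conditioned field at individual sites. We write $\la f,f'\ra=\sum_xf_xf'_x$.

\begin{theorem}\label{height}
Under {\rm(H)} there is $\delta>0$ such that
\[\sup_{x\in\Z^d}\big|E(\varphi_x\,|\,\Omega_N^+)-\sqrt g\,h_N(x/N)\big|=O(N^{-\delta})\]
and, for each $B$, uniformly over finitely supported $f$ with $\sum_x|f_x|\leq B$,
\[\log E\big(e^{\la f,\,\varphi-\sqrt g\,h_N(\cdot/N)\ra}\,\big|\,\Omega_N^+\big)=\tfrac12\la f,Gf\ra+O(N^{-\delta}).\]
In particular, the conditional law of $\varphi-\sqrt g\,h_N(\cdot/N)$, seen from any sequence of sites, converges weakly to $P$. In the setting of Theorem \ref{expansion},
\begin{equation}\label{profile}
h_N-\sqrt{4k\log N}\;u\longrightarrow0\quad\text{locally uniformly on }\R^d\setminus\partial V .
\end{equation}
\end{theorem}

This proves the convergence conjectured in \cite{FFM} for the lattice fields satisfying (H), among them the membrane model in $d\geq5$. For $k\geq2$ we have $u>1$ inside the cube, as \cite{FFM} observed for the ball. The constant height $\sqrt{4kg\log N}$ stated in \cite[Theorem 1.2]{Kurt} is therefore correct only for $k=1$. We do not find the best $\delta$, nor a closed form for $I^*$ when $k\geq2$.

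Theorem \ref{formula} is proved in Sections 2 and 3, Theorem \ref{expansion} in Section 4, and Theorem \ref{height} in Section 5. Section 6, which does not depend on these, contains the facts on $G$ and $\mu$. Replacing $\varphi$ by $\varphi/\sqrt g$, we assume from now on that $g=1$. Throughout, $N$ is large, the positive constants $c,C$ do not depend on $N$, and $\delta\in(0,s)$ may be decreased finitely often. We put
\[T=N^{2k},\qquad a=\sqrt{2\log T},\qquad \|f\|_G^2=\la f,Gf\ra .\]

\section{Proof of the upper bound in Theorem \ref{formula}}

As in \cite{Kurt,LS}, we condition on a long-range part of the field so that small boxes become independent. We then bound the cost of each box from below by an \emph{affine} function of the long-range part. This bound holds for all its values, so the remaining expectation is Gaussian and no exceptional events arise. The slopes come from the dual of \eqref{MN}, which we describe first.

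The function $U$ is positive, decreasing and strictly convex, $|U'(t)|\leq C(1+|t|)$, and $U(t)\sim\Phi'(t)/t$ as $t\to\infty$. Since $\cH$ embeds in $L^{2d/s}$, problem \eqref{MN} has a unique minimiser. Its Euler--Lagrange equation is
\begin{equation}\label{EL}
h_N=R*\rho_N,\qquad\rho_N=-T\,U'(h_N)1_V\geq 0 .
\end{equation}
Thus $h_N\geq0$, so $\rho_N$ is bounded and $h_N$ is continuous. We have $u\geq1$ on $V$ (Lemma \ref{frostman}). Testing \eqref{MN} with $au$ gives
\begin{equation}\label{apriori}
\tfrac12\cE(\rho_N)\leq M_N\leq\tfrac12a^2\cC+o(1),\qquad\int\rho_N\leq\int u\rho_N\leq\|u\|\,\|h_N\|\leq Ca .
\end{equation}
For $\lambda\geq0$ let $W(\lambda)=\inf_{t\geq0}(U(t)+\lambda t)$. This function is concave and nondecreasing, $W(0)=0$, and $W(\lambda)\sim\lambda\sqrt{2\log(1/\lambda)}$ as $\lambda\downarrow0$. For functions $\rho\geq0$ on $V$ put
\[\Psi(\rho)=T\int W(\rho/T)-\tfrac12\cE(\rho).\]
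On $V$ we have $TW(\rho/T)\leq TU(h_N)+\rho h_N$, with equality for $\rho=\rho_N$. Hence
\begin{equation}\label{dual}
\Psi(\rho_N)=M_N,\qquad\Psi(\rho)\leq M_N-\tfrac12\cE(\rho-\rho_N).
\end{equation}

For a positive measure $\nu$ on $V$ and small $\eps$, let $\nu^\eps$ be the density of the image of $\nu\otimes{\rm Unif}(V)$ under $(x,y)\mapsto(1-2\eps)x+\eps y$. It has the mass of $\nu$ and vanishes outside $(1-\eps)V$. Scaling and Jensen's inequality give
\begin{equation}\label{smooth}
\begin{gathered}
\|\nu^\eps\|_\infty\leq C\eps^{-d}\nu(V),\qquad\cE(\nu^\eps)\leq(1+C\eps)\cE(\nu),\\
\int W(\rho^\eps/T)\geq(1-C\eps)\int W(\rho/T),\qquad\int\rho^\eps\log\rho^\eps\leq\int\rho\log\rho+C\eps\int\rho .
\end{gathered}
\end{equation}
To pass to the lattice, let $\square_x=N^{-1}(x+[-\frac12,\frac12)^d)$ and $[\rho]_x=N^s\int_{\square_x}\rho$. Thus $[\rho]_x$ is the average of $\rho/T$ over $\square_x$.

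The estimate for one box is the following.

\begin{lemma}\label{box}
For each $c_0>0$ there is $\eta>0$ such that the following holds for large $N$. Let $(X_x)_{x\in D}$, $|D|\leq N^\eta$, be a centred Gaussian vector with unit variances and with correlations at most $1-c_0$ between distinct sites. Let $0\leq\lambda_x\leq N^{-k}$. Then for all $t\in\R^D$,
\[-\log P(X_x\geq-t_x\ \forall x\in D)\geq(1-N^{-\eta})\sum_{x\in D}\big(W(\lambda_x)-\lambda_xt_x\big).\]
\end{lemma}

\begin{proof}
Let $t_*=\min_x t_x$ and $r=\sqrt{(k/2)\log N}$, so that $U(r)=N^{-k/4+o(1)}$. If $t_*\leq r$, the left side is at least $U(t_*)\geq N^{-k/3}(1+(t_*)_-)$. The right side is at most $N^{\eta-k/2}(1+(t_*)_-)$, so $\eta\leq k/6$ suffices.

If $t_*>r$, put $p_x=\Phi(-t_x)\leq N^{-k/4}$. For $x\neq y$ the variance of $X_x+X_y$ is at most $4-2c_0$, so
\[P(X_x<-t_x,\,X_y<-t_y)\leq\Phi\big(-(1+c)\min(t_x,t_y)\big)\leq N^{-c'}(p_x+p_y).\]
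The left side in the lemma is at least $P(\exists x:X_x<-t_x)$. By Bonferroni's inequality this is at least $(1-N^{\eta-c'})\sum_x p_x$. It remains to take $\eta$ small and use $p_x\geq(1-p_x)U(t_x)$ and $U(t_x)\geq W(\lambda_x)-\lambda_xt_x$.
\end{proof}

The upper bound is the case $w=0$ of the next proposition. General $w$ will be used in Section 5.

\begin{proposition}\label{upper}
Let $\eps=N^{-\tau/(4d)}$. There are $\delta>0$ and $\omega\in[1-N^{-\delta},1]$ such that, with $\lambda^*=\omega[\rho_N^\eps]$, for all $w:\Z^d\to\R$,
\[\log P(\varphi+w\geq0\text{ on }V_N)\leq-N^sM_N+\la\lambda^*,w\ra+N^{s-\delta}.\]
\end{proposition}

\begin{proof}
By \eqref{apriori} and \eqref{smooth}, $\rho_N^\eps\leq N^{\tau/3}$. So $\lambda=[\rho_N^\eps]$ is at most $N^{-k}$, and it is supported in $V_N$. Take $c_0$ from Lemma \ref{decomp}, $\eta$ from Lemma \ref{box}, and $L=\lfloor N^{\eta/(2d)}\rfloor$. Write $\varphi=\xi+\psi$ as in Lemma \ref{decomp}, where $\xi$ has range $L$ and variance $v^2\in[1-N^{-c},1]$.

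Place boxes with $L^2$ sites per side periodically, with period $L^2+L$. Let $\Lambda$ be the intersection of their union with $V_N$. The restrictions of $\xi$ to different boxes are independent. In each box apply Lemma \ref{box} with $X=\xi/v$ and $t=(\psi+w)/v$. Its left side is nonnegative, so we may multiply its right side by $v$. We get
\[\log P(\varphi+w\geq0\text{ on }V_N\,|\,\psi)\leq-(1-N^{-\eta})\sum_{x\in\Lambda}\big(vW(\lambda_x)-\lambda_x\psi_x-\lambda_xw_x\big).\]
The variance of $\la\lambda1_\Lambda,\psi\ra$ is at most $\|\lambda1_\Lambda\|_G^2\leq\la\lambda,|G|\lambda\ra$, where $|G|$ has entries $|G(x,y)|$. Integrate out $\psi$, and average the resulting bounds on the logarithm over all translates of the grid. With $\omega=(1-N^{-\eta})(1+1/L)^{-d}$ this gives
\[\log P(\varphi+w\geq0\text{ on }V_N)\leq-\omega v\sum_xW(\lambda_x)+\omega\la\lambda,w\ra+\tfrac12\la\lambda,|G|\lambda\ra .\]
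By concavity, $\sum_xW(\lambda_x)\geq N^sT\int W(\rho_N^\eps/T)$. By Lemma \ref{discrete}, $\la\lambda,|G|\lambda\ra\leq N^s(\cE(\rho_N^\eps)+CN^{-\tau/3})$. Both terms of $\Psi(\rho_N)=M_N$ are $O(\log N)$ by \eqref{apriori}, so \eqref{smooth} finishes the proof.
\end{proof}

\section{Proof of the lower bound in Theorem \ref{formula}}

The FKG inequality is not available. \v Sid\'ak's inequality for symmetric strips would replace $U$ by about $2U$, which changes the constant $A$. We use instead a one-sided version, in which the constraints are replaced one at a time by exponential tilts. The idea that centring can take the place of symmetry in Gaussian correlation inequalities comes from \cite{SW}; see also \cite{NT}.

Call a probability density $p$ on $\R$ \emph{strongly log-concave} if $p(t)e^{t^2/2}$ is log-concave. We use three classical facts.
\begin{itemize}
\item If $P$ is reweighted by a log-concave function of finitely many coordinates, each $\varphi_x$ has a strongly log-concave density. This follows from Pr\'ekopa's theorem \cite{Pre} that marginals of log-concave functions are log-concave.
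\item A variable with such a density has the law of $S(Z)$, with $Z$ standard normal and $S$ nondecreasing and $1$-Lipschitz \cite{Caf}.
\item A variable $Y$ with log-concave law satisfies $(EY^4)^{1/4}\leq CE|Y|$, with $C$ universal \cite{Bor}.
\end{itemize}

\begin{lemma}\label{onedim}
There is $r_0$ such that, for every centred $X$ with a strongly log-concave density, all $r\geq r_0$ and all $b\in\R$,
\[E\big(e^{bX};X\geq-r\big)\geq\exp\big(-(1+e^{-r^2/5})U(r)\big).\]
\end{lemma}

\begin{proof}
Write $X=S(Z)$ and $r'=r-\Phi'(r-1)$. Then
\[0=EX\leq S(-r')+E(Z+r')_+\leq S(-r')+r'+\Phi'(r')\leq S(-r')+r.\]
Hence $p:=P(X<-r)\leq\Phi(-r')\leq(1+e^{-r^2/3})U(r)$ for large $r$.

Let $Y=bX$ and $v=E|Y|$, so that $EY_+=v/2$. H\"older's inequality gives $E(|Y|;X<-r)\leq Cvp^{3/4}\leq v/4$. Since $e^y\geq1+y+y_+^2/2$,
\[E(e^Y;X\geq-r)\geq1-p-Cvp^{3/4}+\frac{v^2}{32}\geq1-p-8C^2p^{3/2}.\]
The claim follows because $\sqrt p\leq e^{-r^2/4}$.
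\end{proof}

\begin{proposition}\label{sidak}
Let $\lambda$ be finitely supported, and suppose that $h=G\lambda\geq r\geq r_0$ on $V_N$. Then
\[-\log P(\Omega_N^+)\leq\tfrac12\|\lambda\|_G^2+(1+e^{-r^2/5})\sum_{x\in V_N}U(h_x).\]
\end{proposition}

\begin{proof}
Let $x\in V_N$, and let $F$ be a finite product of factors $1_{\{\varphi_y\geq0\}}$ and $e^{b_y(\varphi_y-h_y)}$ with $y\neq x$. After reweighting $P$ by $F$, the variable $\varphi_x$ has full support, since $G$ is strictly positive definite. So there is $b_x$ such that $\varphi_x-h_x$ is centred after reweighting $P$ by $Fe^{b_x(\varphi_x-h_x)}$. Lemma \ref{onedim}, applied under this measure with $b=-b_x$, gives
\[E\big(F1_{\{\varphi_x\geq0\}}\big)\geq\exp\big(-(1+e^{-r^2/5})U(h_x)\big)\,E\big(Fe^{b_x(\varphi_x-h_x)}\big).\]
Apply this to each site of $V_N$ in turn. The expectation left at the end is
\[Ee^{\la b,\varphi-h\ra}=\exp\big(\tfrac12\|b\|_G^2-\la b,G\lambda\ra\big)\geq\exp\big(-\tfrac12\|\lambda\|_G^2\big).\qedhere\]
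\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}, the lower bound]
With $\eps=N^{-\tau/(4d)}$ put
\[\tilde h(x)=\frac1{|V|}\int_Vh_N\big((1-2\eps)x+\eps y\big)\,dy .\]
Then $\tilde h=R*\tilde\rho$, where $\tilde\rho$ is $(1-2\eps)^{2k}$ times the same average of $\rho_N$. It is supported in a fixed ball, $\tilde\rho\leq N^{\tau/3}$, and $\cE(\tilde\rho)\leq(1+C\eps)\|h_N\|^2$. For $x\in V'=(1+\eps)V$ the average involves only points of $V$. By Jensen's inequality,
\[\int_{V'}U(\tilde h)\leq(1+C\eps)\int_VU(h_N),\qquad\sup_{V'}U(\tilde h)\leq C\eps^{-d}M_N/T\leq N^{-k}.\]
Let $h=G[\tilde\rho]$. For $x\in V_N$ we have $\square_x\subset V'$, and $|h_x-\tilde h|\leq CN^{-2\tau/3}$ on $\square_x$ by Lemma \ref{discrete}. In particular $h_x\geq\sqrt{k\log N}$. Now $|U'|\leq CU\log N$ on $[0,2\log N]$, and $U\leq N^{-d}$ on $[\log N,\infty)$. Therefore
\[\sum_{x\in V_N}U(h_x)\leq(1+N^{-c})\,N^sT\int_VU(h_N)+C.\]
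Lemma \ref{discrete} also gives $\|[\tilde\rho]\|_G^2\leq N^s(\|h_N\|^2+N^{-c})$. Proposition \ref{sidak} and \eqref{apriori} yield $-\log P(\Omega_N^+)\leq N^sM_N+N^{s-\delta}$.
\end{proof}

\section{Proof of the expansion in Theorem \ref{expansion}}

In this section $k$ is an integer and $V=[-1,1]^d$. The letter $F$ denotes a relatively open face of codimension $n=2k-1$, with coordinates $(y,z)$, and $t(y)=1-|y|_\infty$ is the distance from $y$ to the boundary of $F$.

By Theorem \ref{formula} it suffices to expand $M_N$. We will reduce this to the behaviour, as $\theta\to\infty$, of
\[D_\theta(\rho)=\frac\theta2\cE(\rho-\mu)+\theta\int(u-1)\rho+\int\rho\Big(\log\frac\rho{\theta^n}-1\Big),\qquad 0\leq\rho\in L^1(V).\]
Minimisers of such functionals are called thermal equilibrium measures \cite{AS}. Here $\mu$ is singular, and the entropy spreads it over a distance of order $1/\theta$ in $n$ directions. This is the source of the coefficient $2k-\frac12=n+\frac12$.

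\begin{proposition}\label{layer}
The number $D=\int(I^*+\log\sigma-1)\,d\mu$ is finite, and $\inf D_\theta\to D$. For each $\eta>0$ there are densities $\bar\rho_\theta$, obtained from $\mu$ by moving mass over distances $O(1/\theta)$, with $\limsup D_\theta(\bar\rho_\theta)\leq D+\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1: the transverse energy.} Let $(p_y)_{y\in F}$ be a measurable family of probability densities on $O$, and $\nu_F=\sigma(y)\,dy\,(p_y(z)dz-\delta_0(dz))$. With $\zeta_z$ the Fourier variable dual to $z$, we claim that
\begin{equation}\label{perp}
\int_FQ(p_y)\sigma(y)^2dy\leq\cE_\perp(\nu_F):=\frac1{\varkappa(2\pi)^d}\int\frac{|\hat\nu_F(\zeta)|^2}{|\zeta_z|^{2k}}\,d\zeta ,
\end{equation}
with equality if each $p_y$ has compact support. Indeed, since $2k=n+1$, the Fourier transform of the Poisson kernel gives
\[\frac1{\varkappa(2\pi)^n}\int_{\R^n}\frac{|\hat p(\zeta)-1|^2}{(|\zeta|^2+\eps^2)^k}d\zeta=\beta\iint\frac{1-e^{-\eps|z|}-e^{-\eps|z'|}+e^{-\eps|z-z'|}}\eps\,p(z)p(z')\,dz\,dz'.\]
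The last fraction is nonnegative and tends to $|z|+|z'|-|z-z'|$ as $\eps\downarrow0$. The claim follows from Fatou's lemma (dominated convergence for compact support) and Plancherel's theorem in $y$.

\emph{Step 2: upper bound.} We use the bounds of Proposition \ref{cube}. They show that $\log\sigma$ and $\log t$ are $\mu$-integrable. They also show that the uniform density $p_y^0$ on $[0,t(y)]^n$ has $I_y(p_y^0)\leq C+n\log(1/t(y))$.

Each $I_y$ is $L^1$-continuous on densities with a given bound and a given compact support. So there is one sequence $p^1,p^2,\dots$ of bounded, compactly supported densities with $I^*(y)=\inf_iI_y(p^i)$. Fix $j$. If $t(y)\leq1/j$, let $p_y=p_y^0$. Otherwise let $p_y$ be the first minimiser of $I_y$ among $p_y^0,p^1,\dots,p^j$. Then $p_y$ is supported in $|z|\leq C_jt(y)$, and $I_y(p_y)$ decreases to $I^*(y)$ as $j\to\infty$. Define
\[\bar\rho_\theta=\sum_F\theta^n\sigma(y)\,p_y(\theta z).\]
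For $\theta>2C_j$ the summands live on the disjoint subsets $\{y\in F,\ |z|\leq t(y)/2\}$ of $V$. So the third term of $D_\theta(\bar\rho_\theta)$ equals $\int(\log\sigma-1+\int p_y\log p_y)\,d\mu$. The second term tends to $\int(\int\ell_yp_y)\,d\mu$ by bounded convergence.

For the first term, note that $\bar\rho_\theta-\mu=\sum_F\nu_F^\theta$, where $\nu^\theta$ denotes the image of $\nu$ under $z\mapsto z/\theta$. Since $|\zeta|\geq|\zeta_z|$, we have $\theta\cE(\nu^\theta)\leq\theta\cE_\perp(\nu^\theta)=\cE_\perp(\nu)$. Split $\nu_F$ into its parts over $\{t\leq\eps\}$ and $\{t>\eps\}$, and apply this and the equality in \eqref{perp} to each. The first part has $\cE_\perp\leq C_j'\mu(t\leq\eps)$. The second parts of different faces stay a positive distance apart. Each is the difference between a measure and a displacement of it by $O(1/\theta)$, so their mutual energies are $O(\theta^{-2})$. Using the triangle inequality for $\cE^{1/2}$ and letting $\eps\downarrow0$, we get
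\[\limsup_{\theta\to\infty}\theta\,\cE(\bar\rho_\theta-\mu)\leq\int\sigma Q(p_y)\,d\mu .\]
Thus $\limsup D_\theta(\bar\rho_\theta)\leq\int(I_y(p_y)+\log\sigma-1)\,d\mu$. As $j\to\infty$ the right side decreases to $D\in[-\infty,\infty)$.

\emph{Step 3: a moment bound.} Let $z_F(x)$ be the normal coordinates of $x$ for the face $F$, and put
\[d_\theta=\Big(\sum_F\frac1{\theta^{-2}+|z_F|^2}\Big)^{-1/2},\qquad w=(\theta d_\theta)^{1/4}.\]
Then $d_\theta$ is comparable to $\theta^{-1}+\min_F|z_F|$, and $w\leq1$ on the faces. Also $|\nabla^iw|\leq Cw\,d_\theta^{-i}$ for $i\leq k$. After multiplying $w$ by a fixed smooth cutoff equal to $1$ on $V$,
\[\|w\|^2\leq C\theta^{1/2}\int_{\R^n}(\theta^{-1}+|z|)^{1/2-2k}dz\leq C\theta .\]
With $H=\theta\cE(\rho-\mu)$, the Cauchy--Schwarz inequality gives $\int w\rho\leq\cC+C\sqrt H$. Next, $r(\log r-1)\geq-rv-e^{-v}$ for $r\geq0$ and all $v$. With $v=\sqrt w$ this gives, for measurable $V'\subset V$,
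\begin{equation}\label{entropy}
\int_{V'}\rho\Big(\log\frac\rho{\theta^n}-1\Big)\geq-\Big(\int_{V'}\rho\Big)^{1/2}\Big(\int w\rho\Big)^{1/2}-\theta^n\sum_F\int_{V'}e^{-c|\theta z_F|^{1/8}}dx .
\end{equation}
Since $w\geq c$ and $u\geq 1$ on $V$, it follows that $D_\theta(\rho)\geq H/2-C(1+\sqrt H)$. So $\inf D_\theta$ is bounded below, and $D$ is finite by Step 2.

\emph{Step 4: lower bound.} Take a sequence $\theta\to\infty$ and densities $\rho=\rho^{(\theta)}$ such that $D_\theta(\rho)$ converges to a finite limit. By Step 3, $H$ and $\int w\rho$ are bounded. In particular $\rho\to\mu$ weakly. For each face let $K_j=\{(y,z)\in F\times O:t(y)>1/j,\ |z|<j\}$. Let $V^j$ be the union over all faces of the sets $\{(y,z):(y,\theta z)\in K_j\}$, which are disjoint for large $\theta$.

For large $\theta$, a point of $V\setminus V^j$ either has $w\geq cj^{1/4}$ or lies within $2/j$ of a face of dimension $s$. Such faces are $\mu$-null, so
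\begin{equation}\label{tight}
\lim_{j\to\infty}\limsup_{\theta\to\infty}\int_{V\setminus V^j}\rho=0 .
\end{equation}
By \eqref{entropy}, the contribution of $V\setminus V^j$ to the third term of $D_\theta$ is nonnegative in the same double limit.

The rescaled densities $\theta^{-n}\rho(y,z/\theta)$ have bounded entropy on each $K_j$, so they are uniformly integrable there. Along a subsequence they converge weakly in every $L^1(K_j)$. By \eqref{tight} and $\rho\to\mu$, the limit has the form $\sigma(y)p_y(z)$ with probability densities $p_y$. The bound on $\int w\rho$ gives $\iint|z|^{1/4}\sigma p_y<\infty$. Hence the negative part of $\sigma p_y\log(\sigma p_y)$ is integrable.

We now bound the lower limits of the three terms of $D_\theta(\rho)$. By weak lower semicontinuity of the entropy on $K_j$, followed by $j\to\infty$, the third is at least $\int(\log\sigma-1+\int p_y\log p_y)\,d\mu$. On $K_j\cap\{\sigma>0\}$ the functions $\theta(u(y,z/\theta)-1)$ converge boundedly almost everywhere to $\ell_y(z)$. By uniform integrability and $u\geq1$, the second is therefore at least $\int(\int\ell_yp_y)\,d\mu$.

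For the first, take $f_F\in C_c^\infty(F\times\R^n)$ and $f=\sum_Ff_F(y,\theta z)$. The summands have disjoint supports for large $\theta$, and $\|f\|^2=\varkappa\int|\nabla^kf|^2$. From $H\geq2\int f\,d(\rho-\mu)-\theta^{-1}\|f\|^2$ we obtain
\[\liminf H\geq\sum_F\Big(2\int f_F\,d\nu_F-\varkappa\int|\nabla_z^kf_F|^2\Big).\]
Cutoffs in $y$ do not increase the last integral. So this inequality extends to $f_F\in C_c^\infty(\R^d)$, and then to Schwartz functions. Optimising in Fourier space and using \eqref{perp}, we find $\liminf H\geq\sum_F\cE_\perp(\nu_F)\geq\int\sigma Q(p_y)\,d\mu$.

Altogether $\lim D_\theta(\rho)\geq\int(I_y(p_y)+\log\sigma-1)\,d\mu$. Finally, $I_y(p)\geq I^*(y)$ whenever $\int|z|^{1/4}p<\infty$. To see this, normalise $p1_{\{|z|\leq j,\,p\leq j\}}$ and let $j\to\infty$. The values of $I_y$ converge, because $\ell_y$ and the kernel of $Q$ are nonnegative and $(p\log p)_-$ is integrable.
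\end{proof}

\begin{proof}[Proof of Theorem \ref{expansion}]
Define $b>0$ by $TU(b)=b^{2n}$, and let $\theta=b^2$. Since $U(b)\sim\Phi'(b)/b$,
\begin{equation}\label{theta}
\frac\theta2=2k\log N-\big(n+\tfrac12\big)\log(4k\log N)-\tfrac12\log(2\pi)+o(1).
\end{equation}
In particular $a-b\to0$. Substituting $t=b+v/b$ in the definition of $W$ gives
\[TW(br/T)=\theta r+\inf_{v\geq-\theta}\Big\{\theta^n\frac{U(b+v/b)}{U(b)}+rv\Big\}.\]
Let $\theta^{-2}\leq r\leq\theta^{2d+1}$ and $v_0=\log(\theta^n/r)$. Uniformly for $|v-v_0|\leq1$, the expression in braces is $r(e^{v_0-v}+v+o(1))$. It is convex in $v$, so its infimum is $r(1+v_0+o(1))$. Therefore, uniformly for $0\leq r\leq\theta^{2d+1}$,
\[TW(br/T)=\theta r-r\Big(\log\frac r{\theta^n}-1\Big)+(1+r)\,o(1).\]
(For $r\leq\theta^{-2}$ both sides are $o(1)$, by monotonicity of $W$.) Moreover
\[\tfrac12\cE(\rho-\mu)+\int(u-1)\rho=\tfrac12\cE(\rho)-\int\rho+\tfrac12\cC .\]
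So for densities $\rho\leq\theta^{2d+1}$ of bounded mass,
\begin{equation}\label{transfer}
\Psi(b\rho)=\tfrac12\theta\,\cC-D_\theta(\rho)+o(1).
\end{equation}
Take $\eps=\theta^{-2}$. By \eqref{apriori} and \eqref{smooth}, we may apply \eqref{transfer} to $\rho_N^\eps/b$ and to $\bar\rho_\theta^{\,\eps}$. The same bounds give $\Psi(\rho_N^\eps)\geq M_N-o(1)$ and $D_\theta(\bar\rho_\theta^{\,\eps})\leq D_\theta(\bar\rho_\theta)+o(1)$. With \eqref{dual} and Proposition \ref{layer}, we conclude that
\[M_N=\tfrac12\theta\,\cC-D+o(1).\]
Together with \eqref{theta} and Theorem \ref{formula}, this is the stated expansion.

If $k=1$, then $\ell_y=0$, $\beta=1/(2\varkappa)$ and $Q(p)=2\beta\int_0^\infty\bar p^{\,2}$, where $\bar p(z)=\int_z^\infty p$. Integrating the inequality $\beta\sigma\bar p^{\,2}+p\log p\geq p+p\log(\beta\sigma\bar p^{\,2})$ gives $I_y(p)\geq\log(\beta\sigma)-1$. Equality holds for $\bar p(z)=1/(1+\beta\sigma z)$, the Gouy--Chapman profile of electrostatics. This $p$ has a moment of order $1/4$, so $I^*=\log(\beta\sigma)-1$ by the end of Step 4.
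\end{proof}

We record a consequence for the next section. By \eqref{dual} and \eqref{transfer}, $\cE(\rho_N-b\bar\rho_\theta^{\,\eps})\leq2\eta+o(1)$. Since $\bar\rho_\theta^{\,\eps}$ is a displacement of $\mu$ by $O(1/\theta)$, uniformly in $f\in C_c^\infty(\R^d)$,
\begin{equation}\label{weak}
\Big|\int f\,d(\rho_N-b\mu)\Big|\leq\big(\sqrt{2\eta}+o(1)\big)\|f\|+C_\eta b^{-1}\|\nabla f\|_\infty .
\end{equation}

\section{Proof of the height estimate}

We return to assumption (H). The conditional mean is the potential of a nonnegative function $\lambda$, the force exerted by the wall. Sections 2 and 3 determine $\lambda$ in the energy norm, which controls the contribution of distant sites. Log-concavity then shows that nearby sites contribute little. We do this for exponential tilts of the conditioned measure as well, and so obtain its Laplace transform.

Fix a smooth, radial, radially nondecreasing $\chi$ with $\chi=0$ on $\{|x|\leq\frac12\}$ and $\chi=1$ on $\{|x|\geq1\}$. Put $R_r=R\,\chi(\cdot/r)$ for $0<r\leq1$.

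\begin{lemma}\label{hlow}
For compact $V'\subset V$ we have $\liminf_N\min_{V'}h_N/a\geq\min_{V'}u$. In particular $h_N\geq(1-o(1))a$ on $V$, and $\|\rho_N\|_\infty+\|h_N\|_\infty\leq N^{o(1)}$.
\end{lemma}

\begin{proof}
For fixed $t\geq0$ we have $TW(at/T)/a^2\to t$. By Fatou's lemma and \eqref{smooth}, $\liminf\Psi(a\mu^\eps)/a^2\geq\frac12\cC-C\eps$ for fixed $\eps$. Then \eqref{apriori} and \eqref{dual} give $\limsup\cE(\rho_N/a-\mu^\eps)\leq C\eps$. Also $\cE(\mu^\eps-\mu)=\cE(\mu^\eps)-2\int u\mu^\eps+\cC\leq C\eps$. Hence $\cE(\rho_N/a-\mu)\to0$.

By Lemma \ref{test}, $h_N\geq R_r*\rho_N=a(R_r*\mu+o(1))$ uniformly, for fixed $r$. The continuous functions $R_r*\mu$ increase to $u$ as $r\downarrow0$, so their minima over $V'$ tend to $\min_{V'}u$. The last assertion follows from \eqref{EL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Let $\sum_x|f_x|\leq B$, so that $|Gf|\leq B$ and $\|f\|_G\leq B$. Constants may depend on $B$, but exponents will not. Let $P_f$ be the probability measure proportional to $e^{\la f,\varphi\ra}1_{\Omega_N^+}dP$, and $m=E_f\varphi$. For $x\in V_N$ let $\lambda_x>0$ be the value at $0+$ of the density of $\varphi_x$ under $P_f$. Put $\lambda=0$ elsewhere. Gaussian integration by parts gives
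\begin{equation}\label{ibp}
m=Gf+G\lambda .
\end{equation}

\emph{Step 1: $\lambda$ is close to $\lambda^*$ in energy.} For finitely supported $f'$ let $\Gamma(f')=\log E_0\,e^{\la f',\varphi-G\lambda^*\ra}$. The Cameron--Martin formula gives
\[E\big(e^{\la f',\varphi\ra};\Omega_N^+\big)=e^{\|f'\|_G^2/2}\,P(\varphi+Gf'\geq0\text{ on }V_N).\]
By Proposition \ref{upper} and the lower bound of Section 3, $\Gamma(f')\leq\frac12\|f'\|_G^2+2N^{s-\delta}$ for every $f'$. Take $f'=\lambda-\lambda^*$. Jensen's inequality under $P_f$, \eqref{ibp} and the convexity of $\Gamma$ give
\[\la f',Gf\ra+\|f'\|_G^2\leq\Gamma(f+f')-\Gamma(f)\leq\Gamma(f+f')+\Gamma(-f).\]
Therefore $\|\lambda-\lambda^*\|_G^2\leq2B^2+8N^{s-\delta}$.

\emph{Step 2: distant sites.} Let $r=N^{-\eta}$ with $\eta>0$ small. The measure $N^{-s}\sum_y\lambda_y^*\delta_{y/N}$ is obtained from $\omega\rho_N$ by moving mass over distances $O(N^{-\tau/(4d)})$. The Lipschitz constant of $R_r$ is at most $Cr^{-2d}$. With Step 1, \eqref{apriori} and Lemma \ref{test} we obtain, uniformly in $x\in\Z^d$,
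\[N^{-s}\sum_yR_r\Big(\frac{x-y}N\Big)\lambda_y=\omega\,(R_r*\rho_N)(x/N)+O\big(r^{-2d}(N^{-\delta/2}+aN^{-\tau/(4d)})\big).\]
By Lemma \ref{hlow}, $0\leq h_N-R_r*\rho_N\leq r^{2k}N^{o(1)}$. By (H2), $G(x,y)\chi(\frac{x-y}{rN})$ equals $N^{-s}R_r(\frac{x-y}N)$ up to a factor $1+O((rN)^{-\tau})$. Since $\lambda\geq0$, for small fixed $\eta$ we conclude that
\begin{equation}\label{far}
(G\lambda)_x=h_N(x/N)+\sum_{y}G(x,y)\Big(1-\chi\Big(\frac{x-y}{rN}\Big)\Big)\lambda_y+O(N^{-c}).
\end{equation}

\emph{Step 3: $\lambda$ is bounded.} For $x\in V_N$ the density $p$ of $\varphi_x$ on $[0,\infty)$ is strongly log-concave. Let $\tilde p$ be one of the probability densities $\lambda_xe^{-\lambda_xt}$ and $\Phi'(t-t_0)/\Phi(t_0)$ on $[0,\infty)$, where $t_0$ solves $-U'(t_0)=\lambda_x$. In both cases $\log(p/\tilde p)$ is concave and vanishes at $0$. So $p\geq\tilde p$ on an initial interval and $p\leq\tilde p$ afterwards, and the mean of $p$ is at most that of $\tilde p$. The two means of $\tilde p$ are $1/\lambda_x$ and $t_0+\lambda_x$. Hence
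\begin{equation}\label{force}
\lambda_xm_x\leq1,\qquad\lambda_x\leq-U'(m_x-\lambda_x).
\end{equation}
Fix $x_0$ and let $w_x=e^{-\eps|x-x_0|}$. By \eqref{ibp} and the first inequality in \eqref{force},
\[\sum_xw_x^2(1+B\lambda_x)\geq\sum_xw_x^2\lambda_x(G\lambda)_x=\|w\lambda\|_G^2+\frac12\sum_{x,y}G(x,y)(w_x-w_y)^2\lambda_x\lambda_y .\]
By (H1), $\|w\lambda\|_G^2\geq c\sum_x w_x^2\lambda_x^2$. By (H2), $G(x,y)$ can be negative only for $|x-y|\leq C$, and then $(w_x-w_y)^2\leq C\eps^2w_xw_y$. So the right side is at least $(c-C\eps^2)\sum_x w_x^2\lambda_x^2$. For a small constant $\eps$, the Cauchy--Schwarz inequality now gives $\lambda_{x_0}^2\leq\sum_x w_x^2\lambda_x^2\leq C$.

\emph{Step 4: nearby sites.} By Step 3 and (H2), the sum in \eqref{far} is at least $-C$. Lemma \ref{hlow} then gives $m_x\geq(1-o(1))a$ on $V_N$. The second inequality in \eqref{force} improves the bound on $\lambda$ to $\lambda\leq N^{-2k+o(1)}$. So the sum in \eqref{far} is at most $(rN)^{2k}N^{-2k+o(1)}$ in absolute value. We have shown that
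\[E_f\varphi_x=(Gf)_x+h_N(x/N)+O(N^{-c})\]
uniformly in $x$ and $f$. The case $f=0$ is the first assertion. The second follows from $\log E_0e^{\la f,\varphi\ra}=\int_0^1\la f,E_{tf}\varphi\ra\,dt$. Convergence of Laplace transforms implies the weak convergence.

\emph{Step 5: proof of \eqref{profile}.} For fixed $r$, \eqref{weak} and $a-b\to0$ show that $R_r*(\rho_N-a\mu)\to0$ uniformly. Take a compact set at distance more than $2r$ from $\partial V$. On it $R_r*\mu=u$, so
\[h_N=au+(R-R_r)*\rho_N+o(1).\]
The middle term is nonnegative, and vanishes at those points of the set which are outside $V$. If $k\geq2$, then $u>1$ inside $V$. By Lemma \ref{hlow} and \eqref{EL}, $\rho_N\to0$ locally uniformly there, and we are done.

If $k=1$, then $u=1$ on $V$, and it remains to show $h_N\leq a+o(1)$. Let $a'=a+a^{-1/2}$. Where $h_N>a'$ we have $\rho_N\leq Ce^{-\sqrt a}$. The Newtonian potential of $\rho_N1_{\{h_N\leq a'\}}$ is at most $a'$ on the support of this measure, and hence everywhere by the maximum principle. So $h_N\leq a'+o(1)$.
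\end{proof}

\section{Green's function and equilibrium measure}

We first check that the models of the introduction satisfy (H1) and (H2).

\begin{lemma}\label{green}
Let $q$ satisfy {\rm(a)} and {\rm(b)}, or let $q(r)=q_kr^k$ with $q_k>0$ and real $k\in(0,d/2)$. Then $G=q(-\Delta)^{-1}$ satisfies {\rm(H1)} and {\rm(H2)}, with $\varkappa=gq_k/(2d)^k$.
\end{lemma}

\begin{proof}
Here $J(\zeta)=q(1-\frac1d\sum_i\cos\zeta_i)$, which gives (H1). Let $\chi_0$ be a smooth cutoff to a small neighbourhood of $0$. The parts of $1/(gJ)$ and $1/(\varkappa|\zeta|^{2k})$ carrying the factor $1-\chi_0$ contribute rapidly decaying terms to $G(0,x)/g$ and $R(x)$. The derivatives of order $j$ of $\chi_0\cdot(1/(gJ)-1/(\varkappa|\zeta|^{2k}))$ are $O(|\zeta|^{2-2k-j})$. After integration by parts, its smooth dyadic piece at $|\zeta|\approx2^{-i}$ contributes at most $C2^{-i(s+2)}(1+2^{-i}|x|)^{-d-3}$. The sum over $i$ is $O(|x|^{-s-2})$.
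\end{proof}

In the next four lemmas we assume (H) and $g=1$.

\begin{lemma}\label{decomp}
There is $c_0>0$ such that, for all large $L$, $\varphi$ has the law of a sum $\xi+\psi$ of independent stationary centred Gaussian fields with the following properties. The variance of $\xi_0$ is at least $1-L^{-c_0}$. The correlation of $\xi_x$ and $\xi_y$ is at most $1-c_0$ for $x\neq y$, and vanishes for $|x-y|_\infty>L$.
\end{lemma}

\begin{proof}
Let $\alpha\in(0,1)$ be a H\"older exponent of $J$, $\eps=L^{-\alpha/4}$, and $f=1/(J+\eps)$. The Fej\'er mean $f_L$ of degree $L$ in each variable satisfies $|f_L-f|\leq C\eps^{-2}L^{-\alpha}\leq\eps$. So $c\leq f_L-\eps\leq1/J$. Give $\xi$ the spectral density $f_L-\eps$, and $\psi$ the remainder. The lower bound on the density yields ${\rm var}(\xi_x-\xi_y)\geq2c$. The remainder is at most $2\eps+\eps^{c'}J^{-1-c'}$, and $J^{-1-c'}$ is integrable for small $c'>0$.
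\end{proof}

\begin{lemma}\label{discrete}
Let $\rho$ be bounded and supported in a fixed ball. For $x\in\Z^d$ and $x'\in\square_x$,
\[\big|(G[\rho])_x-R*\rho(x')\big|\leq CN^{-\tau}\|\rho\|_\infty,\qquad\big|N^{-s}\la[\rho],G[\rho]\ra-\cE(\rho)\big|\leq CN^{-\tau}\|\rho\|_\infty^2 .\]
The same holds with $|G|$ in place of $G$.
\end{lemma}

\begin{proof}
By (H2), $|N^sG(x,y)-R(x'-y')|\leq CN^{-\tau}|x'-y'|^{-s-\tau}$ for $x'\in\square_x$ and $y'\in\square_y$, and likewise for $|G|$. (When $|x-y|$ is bounded, each term on the left satisfies this bound.) The right side is locally integrable, since $s+\tau<d$.
\end{proof}

\begin{lemma}\label{test}
Let $x\in\R^d$ and $0<r\leq1$. For signed measures $\nu$ on $V$ of finite energy and functions $\lambda$ on $V_N$,
\[|R_r*\nu(x)|\leq Cr^{-2d}\cE(\nu)^{1/2},\qquad\Big|\sum_yR_r(x-y/N)\lambda_y\Big|\leq Cr^{-2d}N^{s/2}\|\lambda\|_G .\]
\end{lemma}

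\begin{proof}
Let $f$ be $R_r(x-\cdot)$ times a fixed smooth cutoff equal to $1$ on $V$. Its derivatives up to order $d$ are $O(r^{-2d})$. So $\|f\|\leq Cr^{-2d}$, which gives the first bound. Let $f_N=f(\cdot/N)$ on $\Z^d$. We have $J(\zeta)\leq CN^{-2k}(1+|N\zeta|^{2d})$, and the differences of $f_N$ of order $d$ are $O(r^{-2d}N^{-d})$. Hence $\int J|\hat f_N|^2\leq Cr^{-4d}N^s$. The second bound follows from the Cauchy--Schwarz inequality in Fourier space.
\end{proof}

We turn to $\mu$. We use the following classical facts \cite[Chapters I--III]{Lan}. One has $u\geq1$ almost everywhere on $V$, $u\leq1$ on ${\rm supp}\,\mu$, and $u\leq2^s$ everywhere. For $k=1$, $u\leq1$ everywhere. Sets of finite $s$-dimensional Hausdorff measure are $\mu$-null.

\begin{lemma}\label{frostman}
We have $u\geq1$ at every point of $V$, and so $u=1$ on ${\rm supp}\,\mu$.
\end{lemma}

\begin{proof}
Let $x\in V$. By convexity $|V\cap B(x,r)|\geq cr^d$ for $r\leq1$. So the average of $R(\cdot-x')$ over $V\cap B(x,r)$ is at most $CR(x-x')$. By dominated convergence, the average of $u$ over this set tends to $u(x)$ as $r\downarrow0$.
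\end{proof}

The location of the support in the last proposition is known; see \cite{Man}. We include its short proof along with the bounds that were used in Section 4.

\begin{proposition}\label{cube}
Let $k$ be an integer and $V=[-1,1]^d$.
\begin{itemize}
\item[(i)] If $k=1$, then $u=1$ on $V$. If $k\geq2$, then $u>1$ in the interior of $V$.
\item[(ii)] The measure $\mu$ is carried by the open faces of dimension $s+1$. On them it has a density $\sigma(y)\leq Ct(y)^{\alpha-1}$, for some $\alpha\in(0,1)$.
\item[(iii)] For $\mu$-almost every $y$, the limit $\ell_y(z)$ exists for all $z\in O$, and $0\leq u(y,z)-1\leq C|z|/t(y)$ whenever $(y,z)\in V$.
\end{itemize}
\end{proposition}

\begin{proof}
For the continuum Laplacian in $y\in\R^j$,
\[-\Delta_y(|y|^2+r^2)^{-s/2}=s\,(|y|^2+r^2)^{-s/2-2}\big((j-s-2)|y|^2+jr^2\big),\]
with an additional positive point mass at $0$ if $j=s+2$ and $r=0$. So $u$ is superharmonic on each open face of dimension $j\geq s+2$, including the interior of $V$. If $\mu$ charged such a face, $u$ would not be harmonic on it. But $u$ would attain its minimum $1$ there, and so be constant, a contradiction. Faces of dimension at most $s$ are $\mu$-null, so the first part of (ii) follows. If $k\geq2$, then $d>s+2$ and $-\Delta u>0$ inside $V$. The minimum principle gives $u>1$ there. The case $k=1$ of (i) is contained in the facts above.

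Let $F$ be an open face of dimension $s+1$, identified with $F\times\{0\}\subset\R^{s+2}$. In $\R^{s+2}$ the kernel $\gamma|x|^{-s}$ is Newtonian. Let $v$ be the potential of the image of $\mu$ under $(y,z)\mapsto(y,|z|)$. It is nonnegative and superharmonic, and $v=u\geq1$ on $\overline F$. So $v\geq v_F$, the probability that Brownian motion in $\R^{s+2}$ hits $\overline F$.

Started within distance $r\leq1$ of a point of $\overline F$, Brownian motion hits $\overline F$ before reaching distance $2r$ from that point with probability at least $c$. Iterating over dyadic scales gives $1-v_F\leq C\,{\rm dist}(\cdot,\overline F)^\alpha$ for some $\alpha\in(0,1)$. Let $y\in F\cap{\rm supp}\,\mu$ and $t=t(y)$. The function $1-v_F$ is harmonic in both halves of $B(y,t)\setminus F$, is at most $Ct^\alpha$ there, and vanishes continuously on $F$. By reflection and the gradient estimate for harmonic functions, it is at most $Crt^{\alpha-1}$ on $\partial B(y,2r)$ for $r\leq t/4$. Let $\bar v$ be the average of $v$ over this sphere. Since $v(y)=1$, Newton's theorem gives
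\[c\,r^{-s}\mu\big(F\cap B(y,r)\big)\leq v(y)-\bar v\leq Cr\,t^{\alpha-1}.\]
Letting $r\downarrow0$ and using the differentiation theorem for measures proves (ii).

For (iii), write $u=u_F+u'$, where $u_F$ is the potential of $\mu|_F$. The other faces are at distance at least $t(y)$ from $(y,0)$, and $u$ is bounded. So $u'$ is smooth within distance $t(y)/2$ of this point, with $|\nabla u'|\leq C/t(y)$. Further,
\[u_F(y,z)-u_F(y,0)=-\gamma|z|\int_{\R^{s+1}}\Big(|y'|^{-s}-(1+|y'|^2)^{-s/2}\Big)(\sigma1_F)(y+|z|y')\,dy'\leq0 .\]
The kernel in this integral is integrable and radially decreasing. So the integral converges as $z\to0$ at every Lebesgue point $y$ of $\sigma$. As $u(y,0)=1$ for $\mu$-almost every $y$, this proves the existence of $\ell_y$, and the bound for $|z|\leq t(y)/2$. For larger $|z|$ the bound holds because $u$ is bounded.
\end{proof}

\end{document}
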